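# The mass of a pseudo-holomorphic integral cycle bounds its topology

Claude

*Autonomous unpublished manuscript*

**Abstract**: *We prove that in a closed almost complex manifold the support of every pseudo holomorphic integral cycle, of any dimension, is a Whitney stratified set whose Betti numbers are bounded in terms of the mass alone. When the almost complex structure is tamed the bound is polynomial, and for smooth submanifolds we find the optimal exponent. For curves we obtain a Castelnuovo bound valid for every almost complex structure: the genus is at most a constant times the square of the area. The proofs rest on a pseudo algebraic blow up of the diagonal.*

*Primary Subject*: 53C38

*Secondary Subjects*: 32Q65, 49Q15, 58A35

## 1 Introduction

In complex projective space a positive integral cycle is algebraic [15] and its mass is its degree. This one number controls its topology: the genus of a curve is at most quadratic in the degree (Castelnuovo), and the Betti numbers of any variety are at most polynomial in it (Milnor [20], Thom). These facts are proved using the equations of the variety. An almost complex manifold has in general no non-constant holomorphic functions, even locally, and its cycles have been studied instead by *blow up analysis*. We begin with what this has given.

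In [25] C. H. Taubes, and in [22] T. Rivière and G. Tian, prove that pseudo holomorphic integral 2-cycles have isolated singularities when a compatible symplectic form exists locally. In [6] C. De Lellis, E. Spadaro and L. Spolaor remove this assumption.

In [3] C. Bellettini uses a *pseudo algebraic blow up* of a point to prove uniqueness of tangent cones in every dimension. In [4] he expresses the excess of the mass ratio through the action of the proper transform on the Fubini-Study form, and deduces an explicit rate of decay for 2-cycles. He proposes the method as an approach to higher dimensions, and to regularity in the absence of a closed taming form.

In [23] L. Spolaor shows that the singular set of a semi-calibrated cycle has codimension at least two, and in [21] it is shown to be countably rectifiable. These theorems do not control the topology of the support; for area minimizers in general the singular set may be fractal [17]. In [27] W. Zhang describes the intersection of a four-dimensional almost complex submanifold with one of codimension two, and asks about higher dimensions.

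In [9] A. Doan and T. Walpuski study whether an area bound implies a genus bound for pseudo holomorphic curves. In dimension four this follows from adjunction, and in dimension at least eight it holds for generic structures. They use [6] to prove it in dimension six under a rigidity assumption on the structure. This circle of ideas is central to the proof of the Gopakumar-Vafa finiteness conjecture [8].

In this work we show that the mass controls the topology, for cycles of every dimension and for every almost complex structure. The statement is necessarily global: in the unit ball of $\mathbb C^2$ the curves $w^2=\varepsilon(z^k-2^{-k})$ have bounded mass, if $\varepsilon=\varepsilon(k)$ is small, and unbounded genus.

The idea is to blow up the diagonal of $\mathcal M\times\mathcal M$, rather than a point of $\mathcal M$, and to take the proper transform of $T\times T$. The almost complex structure does not in general extend continuously to this blow up. Nevertheless the Fubini-Study form remains positive up to a bounded error, and this bounds the mass of the proper transform. Its exceptional part records all limits of secants of $T$, from which we recover the singularities and the critical points of height functions.

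Several ingredients come from the integrable theory. Lemmas 2.4 and 2.5 are modelled on the deformation to the normal cone and the refined Bézout theorem [11], and on Demailly's self-intersection inequality [7]. The use of secants and the stratification scheme are Whitney's [26], and Lemma 3.2 adapts the principle of Lagrangian specialization [16]. Critical points are counted as in Chern and Lashof [5].

**Setting and main statements.** Let $(\mathcal M,J)$ be a closed smooth almost complex manifold of real dimension $2n$, with a Hermitian metric $g$. A positive-$(p,p)$ integral cycle is an integral $2p$-current $T$ with $\partial T=0$ whose approximate tangents are almost everywhere positively oriented $J$-invariant planes. Its mass is $M(T)$. We say that $J$ is *tamed* if there is a closed two-form $\omega$ with $\omega(v,Jv)>0$ for $v\ne0$.

A *Whitney stratification* of a compact set $X$ is a finite partition into connected smooth submanifolds with the following property. If points $x_i$ of a stratum $S'$ and points $a_i$ of another stratum $S$ converge to a point of $S$, if $T_{x_i}S'\to\tau$, and if the secants $\overline{x_ia_i}$ converge to a line $l$ in a chart, then $l\subset\tau$. Such a set is triangulable [13]. We write $b(X)$ for the sum of the Betti numbers over an arbitrary field.

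**Theorem 1.1.** *There is an increasing function $\Phi$, depending only on $(\mathcal M,J,g)$, such that the following holds. The support $X$ of any positive-$(p,p)$ integral cycle $T$ has a Whitney stratification by $J$-holomorphic submanifolds $S_1,\dots,S_\ell$, and*

$$b(X)+\ell+\sum_{i}\mathcal H^{\dim_{\mathbb R}S_i}(S_i)\le\Phi(M(T)).$$

*If $J$ is tamed one can take $\Phi(d)=Cd^{\kappa}$, with $\kappa$ depending only on $n$.*

**Theorem 1.2.** *There is a constant $C=C(\mathcal M,J,g)$ such that:*

*(i) every closed connected simple $J$-holomorphic curve of area $A$ has genus at most $CA^2$, whether or not $J$ is tamed;*

*(ii) if $J$ is tamed, every closed $J$-holomorphic submanifold $X$ of complex dimension $p$ carries a Morse function with at most $C\,\mathrm{vol}(X)^{p+1}$ critical points. In particular $b(X)\le C\,\mathrm{vol}(X)^{p+1}$.*

Smooth hypersurfaces of $\mathbb{CP}^{p+1}$ show that the exponents in Theorem 1.2 are optimal. By (i), Gromov's compactness theorem applies to any sequence of simple curves of bounded area, with no assumption on the genus. We do not claim optimality in Theorem 1.1: without a taming form our $\Phi$ is an iterated exponential.

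## 2 Preliminaries.

We work in a closed almost Hermitian manifold $(W,J)$, which will be one of finitely many manifolds built from $\mathcal M$. We fix a two-form $\omega$ with $\omega(v,Jv)=|v|^2$. In the tamed case we take $\omega$ closed, changing the metric if necessary. Otherwise we take it of type $(1,1)$.

The letter $\Phi$ denotes an increasing function depending only on the ambient data. It may change from line to line, and *it is always a polynomial in the tamed case*. Dimensions of pseudo holomorphic objects are complex dimensions.

We need a version of Wirtinger's inequality. If $\beta$ is a real two-form and $h$ an inner product on a complex vector space of dimension $m$, then

$$\beta(v,Jv)\ge h(v,v)\ \text{ for all }v\quad\Longrightarrow\quad\beta^m\ge m!\,\mathrm{vol}_h. \tag{1}$$

Indeed $\beta^m-(\beta^{1,1})^m$ is a positive combination of the non-negative forms $(\beta^{2,0})^j\wedge(\overline{\beta^{2,0}})^j\wedge(\beta^{1,1})^{m-2j}$.

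**Lemma 2.1.** *Let $\psi$ be a smooth $k$-form, $k\ge2$, on a closed Riemannian manifold. There are $c,C>0$ such that every integral $k$-current $R$ with $\langle\psi,\vec R\rangle\ge1$ a.e. satisfies:*

*(a) if $M(R)\le c$, then $M(R)\le CM(\partial R)^{k/(k-1)}$;*

*(b) if $x\in\operatorname{spt}R$, $r\le1$ and $\partial R=0$ in $B_r(x)$, then $\|R\|(B_r(x))\ge cr^k$.*

***proof of Lemma 2.1.*** For (a) we may assume that $M(\partial R)$ is small. The isoperimetric inequality ([10] 4.4.2) gives $R'$ with $\partial R'=\partial R$ and $M(R')\le CM(\partial R)^{k/(k-1)}$. It then gives $R''$ with $\partial R''=R-R'$ and $M(R'')\le CM(R-R')^{1+1/k}$. For $c$ small,

$$M(R)\le R(\psi)=R'(\psi)+R''(d\psi)\le CM(R')+\tfrac12M(R).$$

For (b), by (a) and slicing, the function $m(\rho)=\|R\|(B_\rho(x))$ satisfies $m^{1-1/k}\le Cm'$ as long as $m\le c$. We integrate this inequality. $\square$

**Varieties.** A positive-$(m,m)$ integral cycle is semi-calibrated. By [23] its support $Y$ is a smooth submanifold $\operatorname{Reg}Y$ outside a closed set $\operatorname{Sing}Y$ of Hausdorff dimension at most $2m-2$. Each connected component of $\operatorname{Reg}Y$ defines a cycle, because its boundary is a flat chain supported in an $\mathcal H^{2m-1}$-null set ([10] 4.1.20). By Lemma 2.1 there are finitely many components.

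We call the closure $Y$ of such a component an *irreducible variety* of dimension $m$. We write $[\![Y]\!]$ for its cycle and put $\deg Y=\mathcal H^{2m}(Y)$. Points are irreducible varieties of dimension $0$. A *variety* is a finite union of irreducible ones, and its degree is the infimum of $\sum\deg Y_i$ over such representations. Since $\deg Y_i\ge c$, the degree bounds the number of components. Products of varieties are varieties. By the constancy theorem, an irreducible variety contained in another one of the same dimension is equal to it.

**Projective fibrations.** A connection on a complex vector bundle $F\to W$ induces an almost complex structure on the bundle of lines $\mathbb P(F)$: one uses $J$ on the horizontal spaces and the standard structure on the fibres. A *projective fibration* $\pi:P\to W$ is a composition of such bundles. Fibre products of them are examples.

A suitable integer combination of Chern forms of the bundles $\mathcal O(1)$ is a closed two-form $\sigma$ on $P$, with integral periods, that tames the fibres. If $\omega$ is closed, then $\sigma+K\pi^*\omega$ is a closed taming form on $P$ for large $K$. Preimages of varieties under $\pi$ are varieties of comparable degree.

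**Lemma 2.2.** *Let $Y\subset P$ be an irreducible variety of dimension $m$, and let $r$ be the maximal complex rank of $\pi$ on $\operatorname{Reg}Y$. The set $Y^\circ$ where this rank is attained is dense in $Y$. Moreover $\pi(Y)$ is a variety of pure dimension $r$ and $\deg\pi(Y)\le C\deg Y$.*

***proof of Lemma 2.2.*** Every almost Hermitian manifold has a Hermitian connection whose torsion has no $(1,1)$ part, the Chern connection [12]. For a pseudo holomorphic map $f$ and vectors $a,b$ of type $(1,0)$, this condition gives $(\nabla_{\bar a}df)(b)=(\nabla_bdf)(\bar a)$. The two sides have opposite types, so

$$\nabla^{0,1}(\partial f)=0. \tag{2}$$

Hence $\wedge^r\partial\pi$ is annihilated by $(\nabla^{0,1})^*\nabla^{0,1}$ on the connected manifold $\operatorname{Reg}Y$. By unique continuation [2], $Y^\circ$ is dense.

The current $R=\pi_*([\![Y]\!]\llcorner\sigma^{m-r})$ is closed and has mass at most $C\deg Y$. By the rank theorem $\pi(Y^\circ)$ is a countable union of $J$-holomorphic submanifolds of dimension $r$. By the coarea formula $R$ is integration over this set, with the complex orientation and the multiplicity

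$$\vartheta(x)=\int_{Y^\circ\cap\pi^{-1}(x)}\sigma^{m-r}>0 .$$

Thus $\operatorname{spt}R=\pi(Y)$, and it remains to see that $\vartheta$ is a.e. an integer.

Let $h:U\to\mathbb R^{2r}$ be a coordinate projection in a chart of $W$. Almost every slice of $[\![Y]\!]$ by $h\circ\pi$ is an integral cycle in $\pi^{-1}(U)$. It is a countable sum of fibres $\pm[\![Y^\circ\cap\pi^{-1}(x)]\!]$. Its tangent planes are vertical, so it remains closed after multiplication by $\chi\circ\pi$ for any smooth $\chi$. Letting $\chi$ tend to the indicator function of a point, we see that each of these fibres is a cycle. As $U$ and $h$ vary this covers $\mathcal H^{2r}$-almost every $x\in\pi(Y^\circ)$. Since $\sigma$ has integral periods, $\vartheta(x)\in\mathbb Z$. $\square$

**The mass of a graph.** Let $s:W\to\mathbb C^{k+1}$ be a smooth map with

$$|\bar\partial s|\le H|s|. \tag{3}$$

Where $s\neq0$, consider $\phi=[s]:W\to\mathbb{CP}^k$ and the one-form $\theta=\operatorname{Im}\langle ds,s\rangle/|s|^2$. We normalize the Fubini-Study form $\omega_{FS}$ so that $d\theta=2\phi^*\omega_{FS}$. Since $|\bar\partial\phi|\le H$,

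$$\phi^*\omega_{FS}(v,Jv)=|\partial\phi(v)|^2-|\bar\partial\phi(v)|^2\ge\tfrac12|d\phi(v)|^2-2H^2|v|^2. \tag{4}$$

Put $K=2H^2+1$. By (1) and (4), if $\Gamma\subset W\times\mathbb{CP}^k$ is the graph of $\phi$ over a positive-$(m,m)$ current, then

$$\langle(K\omega+\omega_{FS})^m,\vec\Gamma\rangle\ge 2^{-m}m!. \tag{5}$$

**Lemma 2.3.** *Assume that $s$ satisfies (3) and has no zeros. The graph of $[s]$ over a positive integral cycle $Y$ has mass at most $\Phi(M(Y))$, where $\Phi$ depends only on $W$, $k$ and $H$. In the tamed case $\Phi$ is linear.*

***proof of Lemma 2.3.*** The form $\phi^*\omega_{FS}$ is exact. If $\omega$ is closed, (5) gives

$$M(\Gamma)\le C\,Y\big((K\omega+\phi^*\omega_{FS})^m\big)=CK^m\,Y(\omega^m)\le CM(Y).$$

The case in which $J$ is not tamed is proved in the appendix. $\square$

**The *pseudo algebraic blow up* of a submanifold.** Let $Z\subset W$ be a closed $J$-holomorphic submanifold with normal bundle $N$. Identify a neighbourhood of $Z$ with a neighbourhood of the zero section, by a diffeomorphism whose differential along $Z$ is complex linear. Realize $N$ as a complex subbundle of $Z\times\mathbb C^k$ and write its points as $(z,v)$.

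With a cut-off $\chi$ equal to $1$ near $Z$, define $s=(\chi v,1-\chi)$ on $W$. This map vanishes exactly on $Z$, and $|s|$ is comparable to the distance from $Z$. Moreover $ds$ is complex linear along $Z$. Therefore $s$ satisfies (3).

Push $J$ forward by the dilation $(z,v)\mapsto(z,v/r)$. As $r\to0$ the result converges smoothly on compact subsets of $N$. In a local trivialization the limit has the form

$$J_0(\dot z,\dot v)=\big(J\dot z,\ i\dot v+B_z(v)\dot z\big),$$

with $B_z(v)\dot z$ real linear in $v$ and antilinear in $\dot z$. Write $B=B'+B''$, where $B'$ is complex linear and $B''$ is antilinear in $v$. Dropping $B''$ amounts to averaging $J_0$ over the rotations $v\mapsto e^{it}v$. The averaged structure is induced by a complex connection on $N$, whose $(0,1)$ part is $\bar\partial+B'/2i$. We use this connection to make $\mathbb P(N)\to Z$ a projective fibration.

Let $q:N\setminus Z\to\mathbb P(N)$ be the quotient map. For a variety $Y\subset W$, the *exceptional set* $E(Y)\subset\mathbb P(N)$ is the set of limits of $q(y_i)$, where $y_i\in Y\setminus Z$ converges to a point of $Z$.

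**Lemma 2.4.** *Let $Y$ be an irreducible variety of dimension $m\ge1$, and let $Y_r$ be the dilation of $[\![Y]\!]$. There are $r_j\downarrow0$ and a positive-$(m-1,m-1)$ integral cycle $D$ in $\mathbb P(N)$, possibly zero, such that $Y_{r_j}\to q^*D$ in $N\setminus Z$ and*

$$\operatorname{spt}D=E(Y),\qquad M(D)\le\Phi(\deg Y).$$

***proof of Lemma 2.4.*** The maps $(s,r)$ have no zeros and satisfy (3) with the same $H$. By Lemma 2.3 their graphs over $Y$ have mass at most $\Phi(\deg Y)$. This has two consequences.

First, $v/r$ is an affine coordinate for $[s:r]$ near $Z$. So for small $r$ the mass of $Y_r$ in $\{|v|\le\rho\}$ is at most $C_\rho\Phi(\deg Y)$. A sequence $Y_{r_j}$ thus converges to an integral cycle $Y_0$ in $N$, which is positive for $J_0$. The supports converge too, by positivity and the lower mass bound of Lemma 2.1.

Second, by Fatou's lemma, the graph $\Gamma$ of $[s]$ over $Y\setminus Z$ has finite mass. This graph is the proper transform of $Y$.

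The area element of $\Gamma$ dominates the $2m$-dimensional Jacobian of $q|_Y$. Hence $Y_r(\zeta\,q^*\gamma)\to0$ for every $2m$-form $\gamma$ on $\mathbb P(N)$ and every $\zeta\in C_c^\infty(N\setminus Z)$. It follows that $dq$ fails to be injective on almost every tangent plane of $Y_0$ in $N\setminus Z$. The kernel of $dq$ is the $J_0$-complex line $\mathbb Cv$, so these planes contain it.

A cycle tangent to a vector field is invariant under its flow, by Cartan's formula. So $Y_0$ is $\mathbb C^*$-invariant in $N\setminus Z$, and it equals $q^*D$ for an integral cycle $D$ with $M(D)\le\Phi(\deg Y)$. Because of the invariance under $v\mapsto iv$, its tangent planes are complex for both $B'+B''$ and $B'-B''$. They are therefore complex for all the structures $B'+tB''$, and positively oriented by continuity in $t$. Taking $t=0$ shows that $D$ is positive.

Clearly $\operatorname{spt}D\subset E(Y)$. For the converse, regard $\mathbb P(N)$ as a subset of $W\times\mathbb{CP}^k$, so that $E(Y)$ is the part of $\overline\Gamma$ lying over $Z$. Let $e\in\mathbb P(N)\setminus\operatorname{spt}D$. By the convergence of supports there is a ball $B_{2\delta}(e)$ which, for large $j$, does not meet the part of $\Gamma$ where $r_j\le|v|\le2r_j$.

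Choose slicing radii $\rho_j\in[r_j,2r_j]$, which we may assume decreasing. The currents $\Gamma\llcorner\{\rho_{j+1}<|v|<\rho_j\}$ have no boundary in $B_{2\delta}(e)$. By (5) and Lemma 2.1, each one that meets $B_\delta(e)$ has mass at least $c\delta^{2m}$. Since $\Gamma$ has finite mass, only finitely many do so. Thus $e\notin E(Y)$. $\square$

For the diagonal of $W\times W$ we take $N=TW$, with the identification $(x,v)\mapsto(x,\exp_xv)$.

**Lemma 2.5.** *If $Y,Y'\subset W$ are varieties of degree at most $d$, then $Y\cap Y'$ and $\overline{Y\setminus Y'}$ are varieties of degree at most $\Phi(d)$. If $Y$ is irreducible and $Y\not\subset Y'$, then $\dim(Y\cap Y')<\dim Y$.*

***proof of Lemma 2.5.*** First let $Y$ be irreducible of dimension $m\ge1$, and let $Z$ be a submanifold as above with $Y\not\subset Z$. The set $F=\overline{Y\setminus Z}\cap Z$ is the projection of $E(Y)$. By Lemmas 2.4 and 2.2 it is a variety of dimension less than $m$ and degree at most $\Phi(d)$.

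Therefore $\operatorname{Reg}Y\setminus F$ is connected. Its intersection with $Z$ is open, closed and proper, hence empty. So $Y\setminus Z$ is dense in $Y$, and $Y\cap Z=F$.

Applying this to the components of $Y\times Y'$ and to the diagonal gives the statement on $Y\cap Y'$. If $Y$ is irreducible, a component of $Y\cap Y'$ of the same dimension would equal $Y$; this gives the last statement. It follows that $\overline{Y\setminus Y'}$ is the union of the components of $Y$ not contained in $Y'$. $\square$

*Remark* 2.1. In the tamed case the proof gives the Bézout inequality $\deg(Y\cap Y')\le C\deg Y\deg Y'$, with no transversality assumption.

## 3 Proof of the bound on the topology.

If $p=n$ the support of $T$ is a union of components of $\mathcal M$. We therefore only consider varieties of dimension less than $n$ in $\mathcal M$.

The blow up of the diagonal gave a connection on $T\mathcal M$. We put the dual connection on the complex dual $T^*\mathcal M$. For an irreducible variety $X\subset\mathcal M$, the *conormal set* $\Lambda(X)\subset\mathbb P(T^*\mathcal M)$ is the closure of

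$$\Lambda^\circ=\{(x,[\zeta]):x\in\operatorname{Reg}X,\ \zeta|_{T_xX}=0\}.$$

**Lemma 3.1.** *Let $X\subset\mathcal M$ be a variety of pure dimension $p$. Then $\operatorname{Sing}X$ is a variety of dimension less than $p$. If $X$ is irreducible, $\Lambda(X)$ is an irreducible variety of dimension $n-1$. Both have degree at most $\Phi(\deg X)$.*

***proof of Lemma 3.1.*** We may assume $p\ge1$. By Lemma 2.4 the set $E=E(X\times X)\subset\mathbb P(T\mathcal M)$ of limits of secants is a variety of degree at most $\Phi(\deg X)$. At a regular point its fibre $E_x$ is $\mathbb P(T_xX)$.

Conversely, suppose that $E_x\subset\mathbb P(V)$ for a complex $p$-plane $V$. In a chart, and in small enough neighbourhoods of $x$, the set $X$ is contained in graphs over $V$ with arbitrarily small Lipschitz constant. The multiplicity one cycle carried by $X$ then has density one at $x$. It has bounded mean curvature, being semi-calibrated, so $x$ is regular by Allard's theorem [1].

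Consequently $\operatorname{Sing}X$ is the projection to $\mathcal M$ of

$$\{(x,[v_0],\dots,[v_p]):[v_i]\in E_x\}\setminus\{v_0\wedge\dots\wedge v_p=0\}.$$

Since $\operatorname{Sing}X$ is closed, it is also the projection of the closure of this difference. The first set is an intersection of preimages of $E$ in a fibre product. The second is a variety because it is a bundle of algebraic sets preserved by parallel transport. Lemmas 2.5 and 2.2 now give the claim on $\operatorname{Sing}X$; the bound on its dimension is [23].

In the same way $\Lambda(X)$ is a variety of controlled degree, since it is the projection of the closure of

$$\{(x,[\zeta],[v_1],\dots,[v_p]):[v_i]\in E_x,\ \zeta(v_i)=0\}\setminus\{x\in\operatorname{Sing}X\ \text{ or }\ v_1\wedge\dots\wedge v_p=0\}.$$

The set $\Lambda^\circ$ is a connected manifold of real dimension $2n-2$, open and dense in $\Lambda(X)$. Some component of $\Lambda(X)$ contains an open part of it. By the constancy theorem that component is all of $\Lambda(X)$. $\square$

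**Lemma 3.2.** *Let $X,A\subset\mathcal M$ be irreducible varieties of degree at most $d$, with $\dim A<\dim X$. There is a variety $B(X,A)\subset A$, of smaller dimension than $A$ and of degree at most $\Phi(d)$, with the following property. Let $x_i\in\operatorname{Reg}X$ and $a_i\in A$, with $x_i\ne a_i$, converge to a point of $A\setminus B(X,A)$. If $T_{x_i}X\to\tau$ and $\overline{x_ia_i}\to l$, then $l\subset\tau$.*

***proof of Lemma 3.2.*** Write the points of $W=\mathbb P(T^*\mathcal M)\times\mathcal M$ as $(x,[\zeta],a)$. We blow up $Z=\{a=x\}$, using the coordinates $a=\exp_xv$. The points of $\mathbb P(N)$ are triples $(x,[\zeta],[v])$.

The variety $Y=\Lambda(X)\times A$ is irreducible. Let $D$ be the cycle given by Lemma 2.4. The components of $\operatorname{spt}D$ project into $A$. Put $j=\dim A$, and let $B(X,A)$ be the union of those projections that have dimension less than $j$. Its degree is bounded by Lemma 2.2. We claim that $\zeta(v)=0$ on all the other components.

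Work in a chart, with a local smooth choice of the representative $\zeta$. The one-form $\zeta(dx)$ vanishes on $\Lambda^\circ$. If $\gamma$ is a $2j$-form on $\mathcal M$, then $\zeta(da)\wedge a^*\gamma$ vanishes on $Y$, because $A$ has real dimension $2j$. Therefore

$$\zeta\Big(d\,\frac{a-x}{r}\Big)\wedge a^*\gamma=0\quad\text{on almost every tangent plane of }Y.$$

In the dilated coordinates we have $a=\exp_x(rv)$, and this form converges locally uniformly to $\zeta(dv)\wedge x^*\gamma$. Hence $(q^*D)\llcorner(\zeta(dv)\wedge x^*\gamma)=0$.

The radial field $v\,\partial_v$ is tangent to $q^*D$. Contracting with it, we find that $\zeta(v)\,x^*\gamma$ vanishes on the tangent planes of $q^*D$. So $\zeta(v)=0$ at every regular point of $D$ where the projection to $\mathcal M$ has complex rank $j$. By Lemma 2.2 such points are dense in the components under consideration, and the claim follows.

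Now let $\tau$ and $l$ be as in the statement. The plane $\tau$ is complex, and every $\zeta\ne0$ annihilating it is a limit of covectors annihilating $T_{x_i}X$. So $\zeta$ and $l$ determine a point of $E(Y)=\operatorname{spt}D$ that does not lie over $B(X,A)$. By the claim $\zeta(l)=0$. Thus $l\subset\tau$. $\square$

**Construction of the stratification.** Let $X=\operatorname{spt}T$ and $d=M(T)$, so that $\deg X\le d$. Start from $X_p=X$. Given a variety $X_j$ of dimension at most $j$, let $A_1,A_2,\dots$ be its distinct components of dimension $j$. Define $X_{j-1}$ as the union of

- the components of $X_j$ of dimension less than $j$;
- $\operatorname{Sing}(\bigcup_iA_i)$;
- the varieties $B(\overline{S'},A_i)$, where $S'$ ranges over the strata of dimension greater than $j$ already constructed.

The strata of dimension $j$ are the sets $A_i\setminus X_{j-1}$. They are disjoint, because by the constancy theorem two components cannot meet at a regular point of their union. Each is obtained from $\operatorname{Reg}A_i$ by removing a closed set of real codimension at least two. So it is a connected smooth $J$-holomorphic submanifold with closure $A_i$.

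By Lemma 3.2 this is a Whitney stratification. By Lemmas 3.1 and 3.2,

$$\sum_S\big(1+\deg\overline S+\deg\Lambda(\overline S)\big)\le\Phi(d). \tag{6}$$

**Morse theory on the stratification.** Fix an embedding $\mathcal M\subset\mathbb R^L$. For a stratum $S$ consider the $L$-dimensional manifold

$$N^*S=\{(y,\xi)\in S\times\mathbb R^L:\xi\perp T_yS\},$$

and put $\partial N^*S=\overline{N^*S}\setminus N^*S$.

**Lemma 3.3.** *The set $\partial N^*S$ has Hausdorff dimension at most $L-2$. The set $N^*S\cap\{|\xi|\le2\}$ has volume at most $\Phi(d)$. For $y_0\in\mathcal M$ and small $r$, the same volume bound holds for*

$$\Big\{\Big(\frac{y-y_0}r,\xi\Big):(y,\xi)\in N^*S,\ |y-y_0|\le3r,\ |\xi|\le2\Big\}.$$

***proof of Lemma 3.3.*** Over a point $(y,[\zeta_0])\in\mathbb P(T^*\mathcal M)$ consider the pairs $(\zeta,\nu)$ with $\zeta\in\mathbb C\zeta_0$ and $\nu\perp T_y\mathcal M$. They form a vector bundle of real rank $L-2n+2$. Map it to $\mathbb R^L\times\mathbb R^L$ by $(y,\operatorname{Re}\zeta+\nu)$, identifying $\operatorname{Re}\zeta$ with a vector of $T_y\mathcal M$ by the Euclidean metric.

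This is a fixed smooth proper map. It sends the part of the bundle over $\Lambda(\overline S)$ onto $\overline{N^*S}$, which gives the first volume bound. The set $\partial N^*S$ comes from the part of $\Lambda(\overline S)$ over $\overline S\setminus S$. By Lemma 2.5 this is a variety of dimension at most $n-2$, which gives the dimension bound.

Finally let $s$ be the map associated with the diagonal of $\mathcal M\times\mathcal M$. On $\mathbb P(T^*\mathcal M)$ the map $(s(y_0,y),r)$ satisfies (3), uniformly in $y_0$ and $r$. Where $|y-y_0|\le3r$, the metric of its graph dominates $c|dy|^2/r^2$. The last bound follows from Lemma 2.3 applied to $\Lambda(\overline S)$. $\square$

We recall what we need from stratified Morse theory ([14], Part I, 3.2–3.7 and 7.5), which applies to any compact Whitney stratified set. A point of $N^*S$ is *non-degenerate* if it lies in no $\overline{N^*S'}$ with $S'\ne S$. A smooth function $f$ is *Morse* if, at each critical point $y$ of each $f|_S$, both the Hessian and the point $(y,\nabla f(y))$ are non-degenerate.

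To a non-degenerate point one attaches a pair of spaces, the normal Morse data, which can be computed in any normal slice. Let $\mu$ be the total dimension of its homology. Then:

**(M1)** $\mu$ is locally constant. Being computed in a normal slice, it is unchanged when the stratified set is multiplied by $\mathbb R$, or cut by a submanifold transverse to the strata.

**(M2)** If $f$ is Morse, its sublevel sets do not change between critical values. At a critical value $c$, the total dimension of $H_*(\{f\le c+\varepsilon\},\{f\le c-\varepsilon\})$ is the sum of $\mu$ over the critical points at that level.

By Lemma 3.3 the non-degenerate points of $N^*S$ form a connected set. In our case $\mu=\mu(S)$ therefore depends only on the stratum.

**Lemma 3.4.** *Every stratum satisfies $\mu(S)\le\Phi(d)$.*

***proof of Lemma 3.4.*** We argue by descending induction on $\dim S$. By Fubini's theorem there is $y_0\in S$ such that almost every vector of $P=(T_{y_0}S)^\perp$ is non-degenerate. Choose a compact set $F$ of non-degenerate vectors that fills at least half of the unit ball of $P$. For $y$ near $y_0$, let $x(y)$ be the point of $S$ near $y_0$ with $y-x(y)\in P$. We write $\xi_P$ for the projection of $\xi$ to $P$.

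If $y\to y_0$ within a stratum $S'\ne S$ and $\xi\perp T_yS'$, the Whitney condition gives (see [18])

$$|\xi-\xi_P|=o(|\xi|),\qquad \xi\cdot(y-x(y))=o\big(|\xi|\,|y-x(y)|\big). \tag{7}$$

Take $r$ small. For $x\in S\cap B_r(y_0)$ and $\rho\in[r,2r]$ put

$$\mathcal C=X\cap(x+P)\cap\overline{B_\rho(x)},\qquad \mathcal L=\mathcal C\cap\partial B_\rho(x).$$

By (7) the plane $x+P$, and the spheres in it centred at $x$ of radius at most $\rho$, are transverse to the strata. So $\mathcal C$ is a cone over $\mathcal L$, by Thom's isotopy lemma [18].

We regard $f\in F$ as a linear function. By (7) and the compactness of $F$, if $r$ is small then $f$ has no critical point on $S'\cap(x+P)$ within $\mathcal C$, for any $S'\neq S$. Moreover $f$ defines a non-degenerate covector at $x$.

A point $y\in S'\cap\mathcal L$ is critical for $f|_{\mathcal L}$ exactly when $f=\xi_P+t(y-x)/r$ for some $\xi\perp T_yS'$ and $t\in\mathbb R$. By (7) we then have $|\xi|,|t|\le2$. These critical points are thus counted by the preimages of a point under

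$$\Psi(y,\xi,t)=\Big(\frac{\operatorname{proj}_{T_{y_0}S}(y-y_0)}r,\ \frac{|y-x(y)|}r,\ \xi_P+t\,\frac{y-x(y)}r\Big).$$

This maps part of $N^*S'\times[-2,2]$ to $\mathbb R^{L+1}$, and its three components determine $(x,\rho,f)$. In the variables $((y-y_0)/r,\xi,t)$ it has a universal Lipschitz constant.

Almost every value of $\Psi$ is regular and, by Lemma 3.3, avoids the images of the sets $\partial N^*S'\times[-2,2]$. For such values $f|_{\mathcal L}$ is Morse. The admissible triples $(x,\rho,f)$ correspond to a set of values of measure at least $c$. By the area formula and Lemma 3.3, we can choose one for which $f|_{\mathcal L}$ is Morse with at most $\Phi(d)$ critical points.

Let $\Sigma$ be the sum of $\mu$ over these points. They lie in strata of larger dimension than $S$, so $\Sigma\le\Phi(d)$ by (M1) and induction. By (M2), $b(\mathcal L)\le\Sigma$.

Now double $\mathcal C$ along $\mathcal L$:

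$$\widehat{\mathcal C}=\{(y,t)\in\mathcal C\times\mathbb R:|y-x|^2+t^2=\rho^2\}.$$

This is a transverse section of $X\times\mathbb R$. It is the suspension of $\mathcal L$, so $b(\widehat{\mathcal C})\le2+\Sigma$. The critical points of $f(y)$ on it are the two poles $(x,\pm\rho)$ and the points $(y,0)$ with $y$ critical for $f|_{\mathcal L}$. At the latter the Lagrange multiplier of $|y-x|^2$ is non-zero, so the Hessian is non-degenerate in the $t$ direction as well. Thus $f$ is Morse on $\widehat{\mathcal C}$.

The two poles lie at the same level, and each contributes $\mu(S)$. By (M2) and the exact homology sequences, the contribution of one level is at most $b(\widehat{\mathcal C})$ plus the contributions of all other levels. Hence $2\mu(S)\le2+2\Sigma$. $\square$

***proof of Theorem 1.1.*** The stratification has been constructed, and (6) bounds the number and the volume of its strata.

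The critical points on $X$ of a linear function $f$ are the preimages of $f$ under the projections $N^*S\to\mathbb R^L$, $(y,\xi)\mapsto\xi$. By Sard's theorem and Lemma 3.3, almost every $f$ is Morse. By the area formula and Lemma 3.3, some Morse $f$ with $|f|\le1$ has at most $\Phi(d)$ critical points. Then (M2) and Lemma 3.4 give $b(X)\le\Phi(d)$.

In the tamed case we have used the linear bounds of Lemmas 2.2 and 2.3, together with sums and products, in a number of steps that depends only on $n$. Since $d\ge c$ when $T\neq0$, this gives $\Phi(d)=Cd^\kappa$. $\square$

## 4 Proof of the sharp bounds.

For a smooth object the blow up of the diagonal computes the first Chern class directly.

**Lemma 4.1.** *Let $X$ be a closed almost complex manifold of dimension $p\ge1$, with diagonal $\Delta\subset X\times X$, and let $\eta$ be a closed taming form on $X\times X$. Let $s:X\times X\to\mathbb C^{k+1}$ be smooth and vanish exactly on $\Delta$, with injective normal derivative. Assume that (3) holds for the metric $\eta(w,Jw)$. Then*

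$$\Big|\int_Xc_1(X)\wedge(\eta|_\Delta)^{p-1}\Big|\le C(p,H)\int_{X\times X}\eta^{2p}.$$

***proof of Lemma 4.1.*** The map $s/|s|$ extends smoothly to the manifold with boundary obtained by replacing $\Delta$ with its normal sphere bundle. So do $\theta$ and $\alpha=[s]^*\omega_{FS}=\frac12d\theta$. Therefore

$$\varphi(t)=\int_{(X\times X)\setminus\Delta}(K\eta+t\alpha)^{2p}$$

is a polynomial of degree at most $2p$.

The forms $\alpha_r=[s:r]^*\omega_{FS}$ are exact on $X\times X$ and converge to $\alpha$ off $\Delta$. For $t\in[0,1]$ we have $(K\eta+t\alpha_r)^{2p}\ge0$, by (4) and (1). Fatou's lemma gives $0\le\varphi(t)\le\varphi(0)$ on $[0,1]$. So all the coefficients of $\varphi$ are bounded by $C\varphi(0)$.

The normal derivative of $s$ is complex linear by (3). On the sphere bundle, $\theta$ is thus a connection form for the circle bundle over $\mathbb P(TX)$, and $\alpha$ represents $\pi c_1(\mathcal O(1))$. By Stokes' theorem and integration along the fibres,

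$$\int\alpha^{p+1}\wedge\eta^{p-1}=\pm\pi\int_{\mathbb P(TX)}\alpha^p\wedge(\eta|_\Delta)^{p-1}=\pm\pi^{p+1}\int_Xc_1(X)\wedge(\eta|_\Delta)^{p-1}.$$

Up to a constant factor this is the coefficient of $t^{p+1}$ in $\varphi$. $\square$

***proof of Theorem 1.2.*** Let $s$ be the map associated with the diagonal of $\mathcal M\times\mathcal M$.

(i) Let $f:\Sigma\to\mathcal M$ be simple, of area $A$. Choose an area form $\eta_0\ge f^*\omega$ on $\Sigma$ with $\int\eta_0\le2A$. The form $\eta=\eta_0\oplus\eta_0$ on $\Sigma\times\Sigma$ is closed, whether or not $\omega$ is. The map $s_f(x,y)=s(f(x),f(y))$ satisfies (3) for $\eta$, with $H$ independent of $f$.

The other hypotheses of Lemma 4.1 fail only at pairs $x\ne y$ with $f(x)=f(y)$, and at pairs $(x,x)$ with $df(x)=0$. There are finitely many of these ([19], Lemma 2.4.1 and Theorem E.1.2). Near a pair of the first kind put $h_i=1$. Near a pair of the second kind put $h_i=z(y)-z(x)$, where $z$ is a holomorphic coordinate.

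Let $h=\sum\chi_ih_i$, where the cut-offs $\chi_i$ have small disjoint supports and equal $1$ near the respective pairs. On the support of $d\chi_i$ we have $|h_i|\le C_f\operatorname{dist}(x,y)\le C_f'|s_f|$. So for small $\varepsilon$ the map $(s_f,\varepsilon h)$ satisfies all the hypotheses of Lemma 4.1, with constant $H+1$. We obtain

$$|2-2\operatorname{genus}(\Sigma)|\le CA^2.$$

Since $A\ge c$, this proves (i).

(ii) We may assume $p\ge1$. Let $d=\mathrm{vol}(X)\ge c$. Give the Grassmann bundle of complex $p$-planes in $T\mathcal M$ the structure induced by the Chern connection. By (2), applied to the inclusion of $X$, the Gauss lift $\gamma(x)=T_xX$ is pseudo holomorphic.

Let $\sigma$ be the first Chern form of the dual tautological bundle, so that $\gamma^*\sigma$ represents $-c_1(X)$. Fix $K_0$ such that $\Omega=\sigma+K_0\omega$ is taming. For $t\ge0$ put

$$\omega_t=\omega+t\gamma^*\Omega,\qquad V(t)=\int_X\omega_t^p>0 .$$

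Then $V$ is a polynomial of degree at most $p$, and $V(0)\le Cd$.

Apply Lemma 4.1 to $s|_{X\times X}$ and $\eta=\frac12\omega_{2t}\oplus\frac12\omega$. Here $\eta|_\Delta=\omega_t$, and $H$ is independent of $X$ and $t$. We get

$$V'(t)=p\int_X(\gamma^*\sigma+K_0\omega)\wedge\omega_t^{p-1}\le Cd\,V(2t)+K_0\big(pV(t)-tV'(t)\big).$$

Let $V^*$ be the maximum of $V$ on $[0,t_0]$. Since $V$ has bounded degree, $V(2t)$ and $t|V'(t)|$ are at most $CV^*$ on this interval. Hence $V^*\le V(0)+Cd\,t_0V^*$. Choosing $t_0=c/d\le1$ gives $V^*\le Cd$, and therefore

$$V(1)\le Ct_0^{-p}V^*\le Cd^{p+1}.$$

By (1) the volume of $\gamma(X)$ is at most $Cd^{p+1}$. The same then holds for $N^*X\cap\{|\xi|\le1\}$, which is the image under a fixed smooth map of a fixed disc bundle restricted to $\gamma(X)$. By the area formula some linear function is Morse on $X$ with at most $Cd^{p+1}$ critical points. $\square$

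## Appendix

We prove Lemma 2.3 when $\omega$ is not closed. The error term in Stokes' theorem is controlled by a level set argument of the kind used by Talenti [24]. We may assume $m,k\ge1$. After multiplying the metric of $W$ by a constant, we may also assume $H\le\varepsilon$, with $\varepsilon$ small in terms of the dimensions.

**Incidence cycles.** Let $Y_j$ be the preimage of $Y$ in the smooth fibre bundle

$$\{(x,[\xi_1],\dots,[\xi_j]):\xi_i(s(x))=0\}\subset W\times(\check{\mathbb{CP}}{}^k)^j,$$

where $\check{\mathbb{CP}}{}^k$ is the dual projective space. Each $Y_j$ is an integral cycle, and $Y_0=Y$.

Take $|\xi_i|=1$ and put $\lambda_i=\xi_i\circ ds/|s|$. This is the component of $d\phi$ along a unit covector. Split a variation of $[\xi_i]$ orthogonally into a part $a_i$ annihilating $s(x)$ and a complex scalar $b_i$. The tangent plane of $Y_j$ is then

$$\Pi=\{(v,a,b):v\in T_xY,\ b_i=-\lambda_i(v)\}.$$

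By the coarea formula, $M(Y_j)$ is the integral over $Y$ and over the $\xi_i$ of the Jacobian of $v\mapsto(v,\lambda_1v,\dots,\lambda_jv)$.

When $\xi_1,\dots,\xi_k$ are nearly orthonormal we have $|d\phi(v)|\le C|\lambda(v)|$. So the mass of the graph is at most $CM(Y_k)$. Since $\lambda_{j+1}$ has real rank at most two,

$$M(Y_{j+1})\le C\int(1+|\nabla\phi|^2)\,d\|Y_j\|,$$

where $\nabla$ is the derivative tangential to $Y_j$. It is therefore enough to prove, for $R=Y_j$ and $d=M(R)$, that

$$\int|\nabla\phi|^2\,d\|R\|\le Ce^{Cd}. \tag{8}$$

**Estimate on the level sets.** Let $2\nu$ be the real dimension of $R$. Write $\omega$ also for the product Hermitian form, and put $u=\log|s|$. We claim that on $\Pi$

$$\begin{gathered}\omega^\nu\ge c,\qquad |\theta|\le C(1+|\nabla u|),\\ du\wedge\theta\wedge\omega^{\nu-1}\ge c|\nabla u|^2-C|\nabla u|,\qquad d\theta\wedge\omega^{\nu-1}\ge c|\nabla\phi|^2-C.\end{gathered} \tag{9}$$

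Replacing each $\lambda_i$ by its complex linear part gives a complex plane $\Pi'$. On $\Pi'$ these inequalities follow from (4) and from the fact that $du+i\theta=\langle ds,s\rangle/|s|^2$ is complex linear up to an error $\varepsilon$.

The map $\Pi'\to\Pi$ that preserves $(v,a)$ is $C\varepsilon$-close to the identity, and it preserves all forms pulled back from $W$. It thus changes the last two expressions in (9) by at most $C\varepsilon|\nabla u||\theta|$ and $C\varepsilon|\nabla\phi|^2$ respectively. This proves the claim.

For a.e. $t$ consider the slice $R_t=\langle R,u,t\rangle$, and put

$$P(t)=M(R_t),\quad F(t)=\int|\nabla u|\,d\|R_t\|,\quad Q(t)=\int\frac{d\|R_t\|}{|\nabla u|},\quad G(t)=d+\int_t^\infty P.$$

Since $R$ is a cycle,

$$R_t(\theta\wedge\omega^{\nu-1})+(R\llcorner\{u>t\})(d\theta\wedge\omega^{\nu-1})=(R\llcorner\{u>t\})\big(\theta\wedge d(\omega^{\nu-1})\big).$$

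By (9) and the coarea formula,

$$F(t)+\int_{\{u>t\}}|\nabla\phi|^2\,d\|R\|\le C\big(P(t)+G(t)\big). \tag{10}$$

The Cauchy-Schwarz inequality gives $P^2\le FQ\le C(P+G)Q$. So wherever $P>0$,

$$-\frac{G'}G=\frac PG\le CQ\Big(\frac1d+\frac1P\Big). \tag{11}$$

By the coarea formula $\int Q\le d$. To estimate $\int Q/P$, divide $\mathbb R$ into at most $1+d/c$ intervals, on each of which $\|R\|(\{u>t\})$ oscillates by at most the constant $c$ of Lemma 2.1. Let $t_1<t_2$ be slicing values in one interval with $P(t_1),P(t_2)\le\delta$. Lemma 2.1 (a) gives

$$\int_{t_1}^{t_2}Q\le M\big(R\llcorner\{t_1<u\le t_2\}\big)\le C\delta^{\frac{2\nu}{2\nu-1}}.$$

In that interval the set $\{P\le\delta\}$ therefore has measure at most $\min\{c,\,C\delta^{2\nu/(2\nu-1)}\}$ with respect to $Q\,dt$. The exponent is larger than one, so the interval contributes at most $C$ to $\int Q/P$.

Integrating (11) now gives $G\le Ce^{Cd}$ everywhere. Taking $t<\min u$ in (10) proves (8), and with it Lemma 2.3. $\square$
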